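\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
{\theoremstyle{definition}\newtheorem{defin}[theorem]{Definition}}

\newcommand{\Abb}{{\mathbb A}}
\newcommand{\Cbb}{{\mathbb C}}
\newcommand{\Pbb}{{\mathbb P}}
\newcommand{\Qbb}{{\mathbb Q}}
\newcommand{\Zbb}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nG}{\overline{\Pbb}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\codim}{codim}
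\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}

\title[Small translates of plane curves]{Small translates of plane
curves, and an arithmetic Grauert--M\"ulich theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the successive minima of a vector bundle on projective
space, at almost all rational points, are given by its
Harder--Narasimhan slopes. This determines the size of the smallest
equation for almost all members of a semistable family of plane curves.
It also proves the Manin--Peyre conjecture for the projective bundle
$\Pbb(E^{\oplus\ell})$, where $E$ is any vector bundle on $\Pbb^N$ of
rank at most $\ell$.

By the same method we determine, for an arbitrary plane curve and almost
all assignments of limits at finitely many primes, the size of the
smallest matrix producing those limits.
\end{abstract}

\maketitle

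\section{Introduction}\label{intro}

Let $\cC$ be a plane curve defined over $\Qbb$. A translate of $\cC$ by
an integer matrix degenerates modulo the primes dividing the determinant,
just as a family of translates over a disc degenerates at the origin. How
small can the matrix be, once these degenerations are assigned? And if
$\cC$ varies in an algebraic family, how small is the best equation among
its translates? We study both questions for almost all values of the
data, by means of an arithmetic form of the theorem of Grauert and
M\"ulich.

The local theory is due to Aluffi and Faber \cite{AF}, who refined work of
Ghizzetti. They classified the limits of translates of an arbitrary plane
curve together with the germs of matrices leading to them. This is the
isotrivial case of the flat completion problem of Harris and Morrison
\cite{HM}. We add nothing to this classification or to its enumerative
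applications. Our subject is the global, arithmetic side of the problem.

To choose a flat completion is to choose a lattice over a discrete
valuation ring. Over a curve such choices glue to a vector bundle, and the
degrees of the equations of the family depend on how far the bundle is
from being balanced. For a general member of a family of rational curves
this is controlled by the Grauert--M\"ulich theorem \cite{GM} and its
extensions (see for example \cite{PRT}). Over $\Zbb$ the local choices
glue to a Euclidean lattice, and one needs its successive minima. The
geometric proof differentiates the destabilizing subbundle, an operation
with no evident meaning for a single lattice.

Our main result, Theorem~\ref{main}, says that the conclusion holds all
the same. Take any system of linear equations whose coefficients are forms
in $y=(y_0,\dots,y_N)$, and let $\mu_1\ge\dots\ge\mu_n$ be the
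Harder--Narasimhan slopes of its sheaf of solutions. Then for almost all
integral $y$, with a power saving, the lattice of integral solutions has
successive minima
$$\lambda_i=|y|^{-\mu_i+O(\eps)}\quad.$$
Peyre proposed the study of such invariants of rational points
\cite{P2}. Their distribution is known for tautological and tangent
bundles of Grassmannians, where the lattices equidistribute \cite{Sc},
\cite{BHW}, and there are bounds for tangent bundles of hypersurfaces in
many variables \cite{BS}. We know of no earlier result for arbitrary
bundles.

One consequence concerns the second question above
(Corollary~\ref{equations}). Another is the conjecture of Manin, with
Peyre's constant, for the bundles of matrices $\Pbb(E^{\oplus\ell})$
(Theorem~\ref{manin}). For a family of plane curves these take the place
of the $\Pbb^8$ of \cite{AF}. Split bundles fall under the work of Strauch
and Tschinkel \cite{ST}. Counting problems on one-sided compactifications
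of groups, such as orbit closures, were studied by Hassett and Tschinkel
\cite{HT} and by Takloo-Bighash and Tanimoto \cite{TT}, and the recent
preprint \cite{M} announces Manin's conjecture for equivariant
compactifications of solvable and of semisimple groups. The varieties in
Theorem~\ref{manin} have in general no dense orbit under any algebraic
group.

The first question is answered in Theorem~\ref{limits}. The exponent is a
slope of the kind introduced by Faltings and W\"ustholz \cite{FW}, and it
can be read off from the germs of \cite{AF}. In \cite{FW} the places are
fixed and the multiplicities grow, while here the multiplicities are fixed
and the primes move. A qualitative form of part of this theorem may be
implicit in \cite{M}. Our statement has a power saving, so it applies also
to sparse sets of moduli, such as the primes.

Precise statements are given in \S\ref{prelim}. The common tool is
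developed in \S\ref{tool}, and applied in \S\ref{family} and
\S\ref{prescribed}. Examples are collected in \S\ref{exs}.


\section{Preliminaries}\label{prelim}

\subsection{}
We work over $\Qbb$, and $T$ denotes a large real number. The
{\em size\/} $|\cdot|$ of a vector, matrix or polynomial is the largest
absolute value of its coefficients and of their conjugates. The successive
minima of a lattice $L$ of rank $n$ are
$\lambda_1(L)\le\dots\le\lambda_n(L)$.

A property depending on $\eps$ holds for {\em almost all\/} $y$ if for
every $\eps>0$ there is an $\eta>0$ such that it fails for only
$O(T^{N+1-\eta})$ of the $y\in\Zbb^{N+1}$ with $|y|\le T$. Throughout,
$N\ge1$.

\subsection{}\label{powers}
The equation
$$y_0^kx_0+y_1^kx_1+y_2^kx_2=0$$
shows what is at stake. By Minkowski's theorem it has a nonzero integral
solution $x$ of size $O(T^{k/2})$. For large $k$ there are far more
vectors $x$ of size $T^{k/2-\eps}$ than there are parameters $y$, so one
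cannot rule out smaller solutions by treating each $x$ in turn. They do
occur, for instance when $y_0=y_1$. The sheaf of solutions is semistable,
and the next theorem shows that for almost all $y$ there is no nonzero
solution of size less than $T^{k/2-\eps}$.

\subsection{}\label{statement}
Let $E\subset\cO^m$ be a saturated subsheaf of rank $n\ge1$ on $\Pbb^N$,
that is, the kernel of a matrix of forms. Up to a twist, every vector
bundle is a subbundle of some $\cO^m$. The Pl\"ucker vector $\omega_E(y)$
consists of integral forms without common factor, of degree
$e(E)=-\deg E$. When $\omega_E(y)\ne0$ we have a subspace
$E_y\subset\Qbb^m$ and a lattice
$$L_y=E_y\cap\Zbb^m\quad.$$
Let $0\le\sigma_1\le\dots\le\sigma_n$ be the negatives of the
Harder--Narasimhan slopes of $E$, each repeated according to the rank of
its graded piece. Their sum is $e(E)$.

\begin{theorem}\label{main}
For almost all $y$, and for $i=1,\dots,n$,
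$$T^{\sigma_i-\eps}\le\lambda_i(L_y)\le T^{\sigma_i+\eps}\quad.$$
\end{theorem}

\subsection{}
A vector bundle $E$ of rank $3$ and a map $F:\Sym^dE\to\cO(a)$ define a
family of plane curves $\cC_y\subset\Pbb(E_y)$. Here and below, $\Pbb$
parametrizes lines.

\begin{corol}\label{equations}
Assume that $E$ is semistable, and that $\cC_y$ is semistable in the sense
of invariant theory for $y$ outside a set of codimension two. Put
$\chi=a-\frac d3\deg E$. Then for almost all primitive $y$ the least size
of an integral equation for $\cC_y$, over all rational coordinate systems,
lies between $T^{\chi-\eps}$ and $T^{\chi+\eps}$.
\end{corol}

The translates of all members of such a family are parametrized by an open
subset of $\Pbb(E^{\oplus3})$. More generally, let $E\subset\cO^m$ be any
subbundle of rank $n$, and let $\ell\ge\max(n,2)$. A point of
$X=\Pbb(E^{\oplus\ell})$ is a pair $(y,\gamma)$, where $\gamma$ is a
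nonzero matrix, up to scalars, with $\ell$ columns in $E_y$. Let $h$ and
$\xi$ be the hyperplane classes in $y$ and in $\gamma$, and let $X^\circ$
be the open set where $\gamma$ has rank $n$. Put
$$\kappa=N+1+\ell\,(n\sigma_n-e(E))\quad.$$

\begin{theorem}\label{manin}
The effective cone of $X$ is spanned by $h$ and $\xi-\sigma_nh$. For the
height $\mathcal H$ of any adelic metric on $-K_X$, with Tamagawa number
$\tau(X)$,
$$\#\{P\in X^\circ(\Qbb):\mathcal H(P)\le T\}\sim
\frac{\tau(X)}{\ell n\kappa}\,T\log T\quad.$$
This is the formula predicted by Manin and Peyre \cite{P1}.
\end{theorem}

\subsection{}\label{markers}
Now fix an arbitrary plane curve $\cC$, with integral equation $F$. As in
\cite{AF}, \S4, let $\nG$ be the normalization of the closure of the graph
of the rational map $\gamma\mapsto F\circ\gamma$ on $\Pbb^8$. The
complement of $G=\PGL(3)$ in $\nG$ consists of the proper transform of
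$\det=0$ and of the divisors lying over the projective normal cone. The
latter are of the five types described in \cite{AF}, \S3.

Let $Y$ be a prime divisor over $\Qbb$ in this complement. Choose a smooth
affine open set $V\subset\nG$ meeting $Y$, \'etale coordinates
$\xi_1,\dots,\xi_8$ on $V$, and a matrix $\gamma$ of regular functions
representing the map to $\Pbb^8$. We take $V$ so small that
\begin{itemize}
\item $U=V\cap Y$ is cut out by $\xi_1$;
\item $\det\gamma$ is a unit times $\xi_1^\delta$, for some $\delta\ge1$;
\item $F\circ\gamma$ is a power of $\xi_1$ times a nowhere vanishing
form $F'$.
\end{itemize}
One more requirement on $V$ is made in \S\ref{taylor}. We spread these
data out over $\Zbb[1/M]$, for a suitable $M$.

A {\em marker\/} for $Y$ at a prime $p\nmid M$ is a point
$P\in V(\Zbb_p)$ at which $\xi_1$ has valuation one. This is the $p$-adic
version of a marker germ in \cite{AF}, and the limit it marks is the
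reduction of $F'(P)$. We use the standard measure on $V(\Zbb_p)$, which
gives each residue disc the mass $p^{-8}$.

\begin{defin}
Fix such divisors $Y_1,\dots,Y_k$, not necessarily distinct, and positive
numbers $u_1,\dots,u_k$. A {\em prescription\/} consists of pairwise
coprime squarefree integers $e_i\in[T^{u_i},2T^{u_i})$, prime to $M$, and
of a marker $P_p$ for $Y_i$ at each $p\mid e_i$. An integer matrix
$\gamma_0$ {\em realizes\/} it if
$\gamma_0\Zbb_p^3=\gamma(P_p)\Zbb_p^3$ for all these $p$.
\end{defin}

In that case $\cC\circ\gamma_0$ reduces modulo each $p$ to a translate of
the marked limit. We measure sets of prescriptions by summing the product
measures over $(e_1,\dots,e_k)$. The markers at $p$ have mass $O(1/p)$.
Their mass is $\gg1/p$ if $p$ is large and splits completely in the field
of constants of $Y$. So the total mass is $T^{o(1)}$, and the
prescriptions with prime $e_i$ already have mass $\gg(\log T)^{-k}$.

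For a subspace $W\subsetneq\Qbb^3$ let $A_W$ be an integer matrix with
independent rows and kernel $W$. Let $w_i(W)$ be the least order along
$Y_i$ of a maximal minor of $A_W\gamma$. Thus
$0\le w_i(W)\le w_i(0)=\delta_i$. Put
$$\sigma(u)=\max_W\ \frac1{\codim W}\sum_i u_i\,w_i(W)\quad.$$

\begin{theorem}\label{limits}
Every matrix realizing a prescription has size $\gg T^{\sigma(u)}$. For
every $\eps>0$ there is an $\eta>0$ such that all prescriptions, outside a
set of mass $O(T^{-\eta})$, are realized by a matrix of size at most
$T^{\sigma(u)+\eps}$.
\end{theorem}

\subsection{}\label{facts}
`Bounded' will mean bounded independently of $T$. We use the following
standard facts, for lattices of bounded rank and for polynomials and
number fields of bounded degree; see \cite{Ca} for the first two.
\begin{enumerate}
\item A lattice $L$ has a {\em reduced\/} basis $r_1,\dots,r_n$, with
$|r_i|\asymp\lambda_i$, in which the $i$-th coordinate of any $v$ is
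$\ll|v|/\lambda_i$. Further, $\prod\lambda_i\asymp\covol L$ and
$\lambda_n(L)\lambda_1(L^\vee)\asymp1$.
\item A symmetric convex body contains
$\gg\text{volume}/\covol L$ points of $L$. A ball of radius
$R\gg\lambda_n$ contains $\ll R^n/\covol L$ points, and their number is
asymptotic to $\text{volume}/\covol L$ as $R/\lambda_n\to\infty$.
\item Let $K$ have degree $\nu$, different $\fd$ and absolute discriminant
$d_K$. A fractional ideal $\fa$ has covolume
$\asymp\Nm\fa\cdot\sqrt{d_K}$, and $\lambda_1(\fa)\ge(\Nm\fa)^{1/\nu}$.
Its dual is $\fd^{-1}\fa^{-1}$, so
$\lambda_\nu(\fa)\ll(d_K\Nm\fa)^{1/\nu}$. An integral ideal of norm
$T^{O(1)}$ has $T^{o(1)}$ divisors, and the sum of $1/\Nm\fa$ over all
such ideals is $T^{o(1)}$.
\item For polynomials, $|PQ|\asymp|P||Q|$. A nonzero polynomial vanishes
at a proportion $O(1/J)$ of the integer points of a box with sides at
least $J$.
\end{enumerate}


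\section{Polynomial solutions}\label{tool}

\subsection{}
We will place each lattice in a family of lattices depending on auxiliary
variables $j$, and look for short vectors that are polynomials in $j$.
These can be differentiated. Producing them by the pigeonhole principle
and then closing their span under derivations is the pattern of the
Siegel--Shidlovskii method \cite{Sh}. The result is
Proposition~\ref{engine}, and it follows from comparing two counts.

\begin{defin}
A {\em system\/} in the variables $j=(j_1,\dots,j_s)$ is a finite list of
triples $(K_i,\alpha_i,g_i)$. Here $K_i$ is a number field,
$\alpha_i\in O_{K_i}[j]$, and $g_i$ is an $n\times n$ matrix over
$O_{K_i}[j]$ with nonzero determinant. We require that the primitive parts
$P_i\in\Zbb[j]$ of the norms $\Nm\alpha_i$ be irreducible over $\Qbb$ and
pairwise non-proportional.

Let $\cO_i$ be the local ring of $K_i[j]$ at the prime $\alpha_i$. A
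{\em solution\/} is a vector $x\in\Zbb[j]^n$ that lies in $g_i\cO_i^n$ for
every $i$.
\end{defin}

Our systems vary with $T$. We assume that $n$, $s$, the number of triples
and all degrees are bounded, and that $d_{K_i}$, $|\alpha_i|$ and $|g_i|$
are at most $T^{O(1)}$.

Let $W\subset\Qbb(j)^n$ be a subspace of dimension $q$, with primitive
Pl\"ucker vector $\omega_W\in\bigwedge^q\Zbb[j]^n$. Extending scalars to
$K_i$, let $c_i(W)$ be the length of
$(W\cap\cO_i^n)/(W\cap g_i\cO_i^n)$. Put
$$\Omega_W=\omega_W\prod_iP_i^{c_i(W)}\quad,\qquad
\fh(W)=|\Omega_W|\quad,\qquad \fh=\fh(\Qbb(j)^n)\quad.$$
The wedge of $q$ solutions lying in $W$ equals $Q\,\omega_W$ for some
$Q\in\Zbb[j]$, by Gauss's lemma, and $Q$ has order at least $c_i(W)$ along
$\alpha_i$. As $P_i$ is irreducible and has order one along $\alpha_i$,
{\em this wedge is a $\Zbb[j]$-multiple of $\Omega_W$.}

Let $p(D)=\binom{D+s}s$, and let $1\le R\le T^{O(1)}$. In the next two
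lemmas the constants implied by $\ll$ and $\gg$ may depend on $D$. Those
in the exponents of $T$ do not.

\subsection{}
\begin{lemma}\label{many}
The number of solutions of degree at most $D$ and size at most $R$ is
$$\gg(R^n/\fh)^{p(D)}\,T^{-O(D^{s-1})}\quad.$$
\end{lemma}

\begin{proof}
Consider one triple $(K,\alpha,g)$, with local ring $\cO$, primitive norm
$P$, and $\nu=[K:\Qbb]$. Row reduction, pivoting each time on an entry of
least order along $\alpha$ and clearing denominators, gives a matrix $S$
over $O_K[j]$ that is invertible over $\cO$ and satisfies
$$Sg\,\cO^n=\alpha^{k_1}\cO\oplus\dots\oplus\alpha^{k_n}\cO\quad.$$
It has bounded degree and size $T^{O(1)}$, and $\sum k_a$ is the length of
$\cO^n/g\cO^n$. The condition on $x$ is that $\alpha^{k_a}$ divide
$(Sx)_a$ for each $a$.

The polynomials $(Sx)_a$ have degree at most $D'=D+O(1)$ and size at most
some $R'\ll T^{O(1)}$, which we take larger than $d_K$. We bound the
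number of their classes modulo $\alpha^k$, for $k=k_a$. There are
$\ll(R'^{\nu}/\sqrt{d_K})^{p(D')}$ elements of $O_K[j]$ of degree at most
$D'$ and size at most $2R'$. Let $\fb$ be the content ideal of $\alpha$,
so that $|P|\asymp\prod_\iota|\iota\alpha|/\Nm\fb$, the product being over
the complex embeddings of $K$. Consider the products $\alpha^kz$, where
$z$ has coefficients in $\fb^{-k}$ and
$|\iota z|\ll R'/|\iota\alpha|^k$ for all $\iota$. They provide
$$\gg\left(\frac{R'^{\nu}}{\sqrt{d_K}\,|P|^k}\right)^{p(D'-k\deg\alpha)}$$
integral multiples of $\alpha^k$ of degree at most $D'$ and size at most
$R'$. Adding these to representatives of distinct classes gives distinct
polynomials. Hence there are $\ll|P|^{k\,p(D)}T^{O(D^{s-1})}$ classes.

Multiply over all $a$ and all triples. The vectors $x$ with coefficients
in $[0,R]$, at least $R^{np(D)}$ in number, fall into
$\ll\fh^{p(D)}T^{O(D^{s-1})}$ classes. Differences of vectors in the
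largest class are solutions.
\end{proof}

\begin{lemma}\label{few}
Assume that $W$ has a basis $x_1,\dots,x_q$ of solutions of bounded degree
and size at most $R$. Then the number of solutions in $W$ of degree at
most $D$ and size at most $R$ is $\ll(R^q/\fh(W))^{p(D)}$.
\end{lemma}

\begin{proof}
Write $x_1\wedge\dots\wedge x_q=Q\,\Omega_W$. There is a bounded integer
point $j^0$ at which the value of $Q\,\Omega_W$ has size
$\gg|Q||\Omega_W|$. Then the $x_a(j^0)$ are independent, and
$|\Omega_W(j^0)|\gg\fh(W)$.

Expand in powers of $j-j^0$ and fix a monomial order. Call the coefficient
of the least monomial occurring in a vector its {\em initial
coefficient.} Let $\Gamma\subset\Zbb^n$ be generated by the initial
coefficients of the solutions in $W$. A wedge of initial coefficients is
either zero or the initial coefficient of the wedge. Hence $\Gamma$ has
rank at most $q$, and $\bigwedge^q\Gamma\subset\Zbb\,\Omega_W(j^0)$. Also,
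$\Gamma$ contains the $x_a(j^0)$. So it has rank $q$, covolume
$\gg\fh(W)$, and $\lambda_q(\Gamma)\ll R$. It therefore has
$\ll R^q/\fh(W)$ elements of size $\ll R$.

Now choose the $p(D)$ coefficients of a solution in $W$ in increasing
order. Two solutions that agree before a given monomial differ at that
monomial by one of these elements. This gives the bound.
\end{proof}

\subsection{}
Derivations of $\Qbb(j)$ act on vectors entry by entry.

\begin{prop}\label{engine}
Fix $\eps>0$ and $\sigma\ge0$. Let $\Theta$ be a set of derivations
$\sum Q_l\,\partial/\partial j_l$ taking solutions to solutions, with
$Q_l\in\Zbb[j]$ of bounded degree and size $\ll T^\eps$. Assume that
$$\fh/\fh(W)\ll T^{\sigma\codim W}$$
for all proper $\Theta$-stable subspaces $W$. Then for large $T$ there are
$n$ solutions, independent over $\Qbb(j)$, of bounded degree and size at
most $T^{\sigma+(n^2+1)\eps}$.
\end{prop}

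\begin{proof}
Start with $W=0$ and $R=T^{\sigma+\eps}$. Suppose that $W$ is proper,
$\Theta$-stable, and spanned by solutions of bounded degree and size at
most $R$, where $R\ge T^{\sigma+\eps}$. The ratio of the bounds in
Lemmas~\ref{many} and~\ref{few} is $\gg T^{\eps p(D)-O(D^{s-1})}$. For a
large fixed $D$ this tends to infinity. So there is a solution outside $W$
of degree at most $D$ and size at most $R$.

Adjoin it, and apply the derivations until the span stops growing. This
takes at most $n-1$ steps. We get a larger $\Theta$-stable subspace,
spanned by solutions of bounded degree and size at most $RT^{n\eps}$.
After at most $n$ rounds we reach $\Qbb(j)^n$.
\end{proof}

To identify stable subspaces we will use the following remark. {\em The
entries of the reduced echelon basis of a $\Theta$-stable subspace are
killed by $\Theta$.} Indeed, the derivative of a basis vector lies in the
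subspace and has all pivot coordinates equal to zero.


\section{Successive minima in an algebraic family}\label{family}

\subsection{}
In this section we prove Theorem~\ref{main} and its two consequences. We
begin with an elementary remark.

\begin{lemma}\label{values}
A nonzero integral form $P$ of degree $e$ satisfies $|P(y)|\ge T^{e-\eps}$
for almost all $y$. Given integral forms without common factor, the
greatest common divisor of their values is at most $T^\eps$ for almost
all $y$.
\end{lemma}

\begin{proof}
We may assume that the degrees are positive. After a unimodular change of
variables, $y_0^e$ occurs in $P$. For fixed $y'=(y_1,\dots,y_N)$, the
first inequality fails only if $y_0$ is within $T^{1-\eps/e}$ of a root.

For the second claim, choose coprime forms $P$, $Q$ in the ideal generated
by the given ones, with $P$ as above. Their resultant in $y_0$ is nonzero
for almost all $y'$. The greatest common divisor is then one of the
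$T^{o(1)}$ divisors $q$ of this resultant. If $q$ divides $P(y)$ for $e+1$
values of $y_0$, then it divides the product of their Vandermonde
determinant and the leading coefficient of $P$. So for $q>T^\eps$, an
interval of length $cT^{2\eps/e(e+1)}$ contains at most $e$ such values,
where $c>0$ is a constant. The claim follows.
\end{proof}

The covolume of $L_y$ is $\asymp|\omega_E(y)|/\gcd\omega_E(y)$, so
$\prod\lambda_i(L_y)\ge T^{e(E)-\eps}$ for almost all $y$. Hence the upper
bounds in Theorem~\ref{main} imply the lower bounds. The upper bounds
follow in turn from the bound for the last minimum, applied to each member
of the Harder--Narasimhan filtration, which is defined over $\Qbb$. So we
only have to show that $\lambda_n(L_y)\le T^{\sigma_n+O(\eps)}$ for almost
all $y$.

\subsection{}\label{digits}
\begin{proof}[Proof of Theorem~\ref{main}]
Put $e=e(E)$; the case $e=0$ is trivial. Let $\Delta$ be a nonzero
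coordinate of $\omega_E$. The corresponding projection $E\to\cO^n$ is an
isomorphism where $\Delta\ne0$. Its inverse is $x\mapsto\Phi x/\Delta$,
for a matrix $\Phi$ of integral forms of degree $e$. For each primitive
irreducible factor $G_i$ of $\Delta$, choose polynomial vectors forming a
basis of $E$ at the generic point of $G_i=0$. Let $g_i(y)$ be the matrix
of their projections.

Fix an integer $b\ge1/\eps$, and let $\rho=\lceil T^{1/b}\rceil$. Given
$y^0\in\Zbb^{N+1}$ with $|y^0|\le2T$, write $y^0=\sum_{l<b}\rho^la_l$ with
$a_l\in\Zbb^{N+1}$ and $|a_l|\le2\rho$. We perturb these digits, setting
$$y(j)=\sum_{l=0}^{b-1}\rho^l(a_l+j_l)\quad,$$
where each $j_l=(j_{l,0},\dots,j_{l,N})$ is a vector of variables. Note
that $y,j_1,\dots,j_{b-1}$ are coordinates over $\Zbb$, so this
substitution preserves irreducibility and primitivity. The triples
$(\Qbb,G_i(y(j)),g_i(y(j)))$ therefore form a system. Its solutions are
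the $x\in\Zbb[j]^n$ for which $\Phi x/\Delta$ is a polynomial in $j$.

Let $\Theta$ consist of the derivations
$$\frac\partial{\partial j_{l+1,c}}-\rho\,\frac\partial{\partial j_{l,c}}
\quad(0\le l<b-1,\ 0\le c\le N)\quad,\qquad
\sum_{l,c}(a_{l,c}+j_{l,c})\frac\partial{\partial j_{l,c}}\quad.$$
They have size $\ll T^\eps$. The first ones span the constant vector
fields killing $y$, and the last one lifts the Euler field. Hence the
functions killed by $\Theta$ are exactly the rational functions of degree
zero in $y$. In particular $\Theta$ kills $\Phi/\Delta$, so it preserves
solutions. Also, a $\Theta$-stable subspace $W$ is the projection of a
saturated subsheaf $E'\subset E$.

Comparing orders along all prime divisors, we see that $\Omega_W$ is a
constant times the projection of $\omega_{E'}$. So it is a nonzero vector
of integral forms in $y$ of degree $e(E')$. Its terms of top degree in
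$j_{b-1}$ show that $\fh(W)\ge\rho^{(b-1)e(E')}$. On the other hand
$\fh\ll\rho^{be}$. Every quotient of $E$ has slope at least $-\sigma_n$,
so $e-e(E')\le\sigma_n\codim W$. Therefore
$$\fh/\fh(W)\ll\rho^{e}\,T^{\sigma_n\codim W}\quad.$$

Proposition~\ref{engine} now gives $n$ independent solutions of size at
most $T^{\sigma_n+O(\eps)}$ and degree at most $D$, with $D$ independent
of $T$ and $y^0$. Let $\eta=\min(\eps/D,1/2b)$. For all but a proportion
$O(T^{-\eta})$ of the integer points $|j|\le T^\eta$, the values of these
solutions are independent. For each solution $x$, the vector
$\Phi x/\Delta$ has integer coefficients once it is multiplied by the
content of $\Delta$. Thus at these points $j$ the following holds for
$y=y(j)$:
\begin{equation}\label{good}
|\Delta(y)|<T^{e-\eps}\qquad\text{or}\qquad
\lambda_n(L_y)\le T^{\sigma_n+O(\eps)}\quad.
\end{equation}

For each $|j|\le T^\eta$, every $y$ with $|y|\le T$ equals $y(j)$ for
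exactly one $y^0$ with $|y^0|\le2T$. Counting pairs $(y^0,j)$, we find
that \eqref{good} fails for $O(T^{N+1-\eta})$ values of $y$.
Lemma~\ref{values} disposes of the first alternative.
\end{proof}

The descent of $W$ to a subsheaf of $E$ is the step taken from Grauert and
M\"ulich. The digits of $y$ are the coefficients of a rational curve of
degree $b-1$, passing through $y$ at time $\rho$. The first derivations in
$\Theta$ move this curve while fixing that point, and they become cheap as
the degree of the curve grows.

\subsection{}
\begin{proof}[Proof of Corollary~\ref{equations}]
Twisting $E$ does not change $\chi$, so we may assume that $E$ is a
subbundle of $\cO^m$. For primitive $y$ and $x_1,\dots,x_d\in L_y$, the
number $F(y;x_1\cdots x_d)$ has bounded denominator and size
$\ll|y|^a\prod|x_i|$. By Theorem~\ref{main}, a reduced basis of $L_y$
gives an equation of size at most $T^{\chi+O(\eps)}$ for almost all $y$.

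Conversely, choose integral invariants $I_1,\dots,I_r$ of ternary forms of
degree $d$, all of the same degree $f$, that cut out the unstable forms.
On the family they give forms in $y$ of degree $f\chi$ without common
factor. By Lemma~\ref{values}, the point $(I_1:\dots:I_r)$ has height at
least $T^{f\chi-\eps}$ for almost all $y$. This point does not depend on
the equation chosen for $\cC_y$, and an integral equation of size $B$
bounds its height by $O(B^f)$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{manin}]
Write $e=e(E)$ and $\sigma=\sigma_n$. We have
$$-K_X=\ell n\,\xi+(N+1-\ell e)h=\ell n(\xi-\sigma h)+\kappa h\quad.$$
Rational points are represented by primitive $y$ and primitive
$\gamma\in L_y^\ell$. At any $\gamma\in L_y^\ell$, the value of a fixed
section of $a\xi-bh$ has bounded denominator and size
$\ll|\gamma|^a|y|^{-b}$.

Let $q$ be the rank of the last Harder--Narasimhan quotient of $E$. Its
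determinant gives a map $\bigwedge^qE\to\cO(-q\sigma)$, surjective outside
a proper closed set $B\subset\Pbb^N$. Applying it to $q$ columns of
$\gamma$, we obtain sections of $q(\xi-\sigma h)$. They have no common
zero on $X^\circ$ away from $B$. So $\xi-\sigma h$ lies in the effective
cone, and
\begin{equation}\label{cutoff}
|\gamma|\gg|y|^\sigma\qquad\text{for }(y,\gamma)\in X^\circ(\Qbb),\
y\notin B\quad.
\end{equation}

Suppose that $a\xi-bh$ has a nonzero section. Restricting to a fiber shows
that $a\ge0$. Assume $b>a\sigma$. By Theorem~\ref{main}, for a Zariski
dense set of $y$ the section vanishes whenever the columns of $\gamma$ are
combinations of a reduced basis of $L_y$ with coefficients in
$\{0,\dots,a\}$. It then vanishes on these fibers, a contradiction. This
determines the effective cone. Peyre's constant $\alpha(X)$ is therefore
$1/\ell n\kappa$, and there is no Brauer factor since $X$ is rational and
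its Picard group is split.

We count fiber by fiber. Fix an anticanonical height
$\mathcal H_0(y)\asymp|y|^{N+1}$ on $\Pbb^N$. Then
$\mathcal H/\mathcal H_0$ is an anticanonical height on each fiber $X_y$.
The Tamagawa number $\tau(X_y)$ is a continuous function of the adelic
point $y$, involving only finitely many places. Its integral for the
Tamagawa measure of $\Pbb^N$ is $\tau(X)$. The condition
$\mathcal H\le T$ confines $\gamma$ to a region comparable to the ball of
radius
$$R=(T/|y|^\kappa)^{1/\ell n}\,|y|^\sigma\quad.$$
If this region contains a $\gamma$ of rank $n$, then
$\lambda_n(L_y)\ll R$. Since $\covol L_y\asymp|y|^e$, {\em every\/} fiber
of $X^\circ$ contributes
\begin{equation}\label{trivial}
\ll R^{\ell n}|y|^{-\ell e}=T/|y|^{N+1}\quad.
\end{equation}

As $R/\lambda_n(L_y)\to\infty$, the contribution of the fiber is
\begin{equation}\label{fiber}
(1+o(1))\,\frac{\tau(X_y)}{\ell n}\,\frac T{\mathcal H_0(y)}\quad,
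\end{equation}
uniformly in $y$. For fixed $y$ this is the asymptotic formula for
projective space \cite{P1}. Its proof by lattice point counting is uniform
here, for three reasons. The metrics are uniformly continuous at the
finitely many places that matter. Matrices of rank less than $n$ form a
proportion $O(\lambda_n/R)$, by \S\ref{facts}(4). Finally, the matrices of
rank $n$ divisible by an integer $c$ form a proportion $O(c^{-\ell n})$,
by the argument for \eqref{trivial}, so M\"obius inversion may be
truncated.

By \eqref{trivial}, the $y\in B$ contribute $O(T)$. By the power saving in
Theorem~\ref{main}, so do the $y$ with
$\lambda_n(L_y)>|y|^{\sigma+\eps/2\ell n}$. For the other $y$,
\eqref{cutoff} forces $|y|^\kappa\ll T$. Those with
$|y|^\kappa>T^{1-\eps}$ contribute $O(\eps T\log T)$, and \eqref{fiber}
applies to the rest. By equidistribution on $\Pbb^N$ \cite{P1} and partial
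summation,
$$\sum_{y\in\Pbb^N(\Qbb),\ |y|\le Q}\frac{\tau(X_y)}{\mathcal H_0(y)}
\sim\tau(X)\log Q\quad.$$
Take $Q=T^{(1-\eps)/\kappa}$, and let $\eps\to0$.
\end{proof}


\section{Translates with prescribed limits}\label{prescribed}

\subsection{}
We turn to Theorem~\ref{limits}. If $\gamma_0$ realizes a prescription,
then some maximal minor of $A_W\gamma_0$ is a nonzero multiple of
$\prod e_i^{w_i(W)}$. Taking a $W$ that attains $\sigma(u)$, we get the
lower bound.

A prescription is realized by any basis of the lattice
$$\Lambda=\{x\in\Zbb^3:x\in\gamma(P_p)\Zbb_p^3\text{ for all }
p\mid e_1\cdots e_k\}\quad,$$
so we have to bound $\lambda_3(\Lambda)$. Rescaling $T$, we assume that
$u_i\le1$.

Theorem~\ref{main} does not apply directly. A marker of type~II involves a
point of $\cC$ modulo $p$, and in positive genus such points have no
rational parametrization. We first show that points of curves are the only
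obstacle (\S\ref{taylor}). We then lift them to number fields of large
degree and small discriminant (\S\ref{fields}). There the modulus becomes
an ideal, which can be moved within its class (\S\ref{normforms}). A
double count concludes the proof (\S\ref{double}).

\subsection{}\label{taylor}
\begin{lemma}\label{ruled}
Each divisor $Y$ of \S\ref{markers} is birational over $\Qbb$ to
$Z\times\Abb^6$, for an integral curve $Z$.
\end{lemma}

\begin{proof}
The hypersurface $\det=0$ is rational. Any other $Y$ maps to matrices
whose image lies in $\cC$. Let $B\subset G$ be the upper triangular
subgroup, acting on the right. Then $\Qbb(\nG)^B$ is the function field of
the variety of flags in $\Pbb^2$. Let $v$ be the restriction to this field
of the valuation of $Y$. Its center lies in the preimage of $\cC$, which
is a $\Pbb^1$-bundle over $\cC$.

The residue field of $v$ is $\Qbb(Y)^B$. Indeed, let
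$\varphi\in\Qbb(Y)^B$, and take a high power of an ample $G$-linearized
line bundle on $\nG$. The pairs of sections on $Y$ with $s_1=\varphi s_2$
form a nonzero $B$-module, which contains an eigenvector. By complete
reducibility it lifts to a pair of eigensections on $\nG$ of equal weight,
and their ratio lifts $\varphi$.

This field has transcendence degree at least $\dim Y-\dim B=2$, so $v$ is
divisorial. If its center is a surface, that surface is ruled. If not, the
residue field is ruled by Abhyankar's theorem on divisors exceptional over
a smooth variety \cite{Ab}. So $\Qbb(Y)^B=\Qbb(Z)(t)$ for a curve $Z$.
Finally, a function field is purely transcendental over the invariants of
a split connected solvable group \cite{R1}, \cite{R2}.
\end{proof}

We take for $Z$ an affine plane curve $\Psi(z_1,z_2)=0$, with $\Psi$
integral and monic of degree $b$ in $z_2$. The last requirement on $V$ is
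that $U$ be an open set $\{\varphi\ne0\}$ in $Z\times\Abb^6$.

Form the Taylor polynomial of order $\delta$ of $\gamma$ at a point
$(z,y')\in U$, in the coordinates $\xi$, and evaluate it on the increment
$ty''$, where $y''\in\Abb^8$. After multiplication by powers of $\varphi$
and $M$, this is a matrix $g(z,y,t)$ of integral polynomials, where
$y=(y',y'')\in\Abb^{14}$. It has two properties.

\begin{enumerate}
\item[(a)] Let $z\in Z(\Zbb_p)$, and let $t$ be a uniformizer of $\Zbb_p$.
Suppose that $y\in\Zbb_p^{14}$ and that $\varphi(z,y')\,y''_1$ is a unit.
Then the point with coordinates $\xi(z,y')+ty''$ in the residue disc of
$(z,y')$ is a marker $P$. Up to a unit, $g(z,y,t)\equiv\gamma(P)$ modulo
$p^{\delta+1}$. So $\det g$ has valuation $\delta$, and the two matrices
span the same lattice. The map $y\mapsto P$ takes Haar measure to $p^2$
times the measure on the markers lying over $z\bmod p$.
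\item[(b)] Let $\mathcal V\subset\Qbb[Z\times\Abb^{14}]$ be the span of
the coefficients in $t$ of all minors of $g$. Call a point $(\zeta,y)$
over a number field {\em generic\/} if no nonzero element of $\mathcal V$
vanishes at it. At such a point, for every $W\subsetneq\Qbb^3$, the least
order in $t$ of a maximal minor of $A_W\,g(\zeta,y,t)$ is $w(W)$.
\end{enumerate}

\subsection{}\label{fields}
By a {\em pair\/} we mean $(e,z)$, where $e\in[Q,2Q)$ is squarefree and
prime to $M$, and $z$ is a smooth point of $Z$ modulo $e$. A point
$\zeta\in Z(O_K)$ {\em lifts\/} the pair if for each $p\mid e$ some
embedding $K\to\Qbb_p$ takes $\zeta$ to a point congruent to $z$.

\begin{lemma}\label{smalldisc}
Let $\eps>0$. There are arbitrarily large $\nu$, and numbers
$\theta\in(0,\eps)$ and $\eta>0$ depending on $\nu$, with the following
property. For large $Q$ there is a nonempty finite family $\mathcal F$ of
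number fields $K$ of degree $\nu$ with points $\zeta\in Z(O_K)$, such that
\begin{enumerate}
\item $d_K\le Q^{2+\eps}$ and $|\zeta|\le Q^{O(1)}$, and the monomials
$\zeta_1^a\zeta_2^i$ with $a<\nu/b$, $i<b$ form a basis of $K$;
\item $K$ has at least $Q^{\theta-o(1)}$ prime ideals with norm in
$[Q^\theta,2Q^\theta]$;
\item with $O(Q^{2-\eta})$ exceptions, each pair is lifted by a proportion
at least $Q^{-1-o(1)}$ of the members of $\mathcal F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $z_1$ weight one, and give $z_2$ a weight so large that $z_2^b$ is
the only heaviest monomial of $\Psi$. For a large integer $c$, let $S$ be
the $\Zbb$-module spanned by the monomials $z_1^az_2^i$ of weight less
than $c$ with $i<b$. Put $\nu=bc$. The rank of $S$ is $r=\nu-O(1)$, where
the constant depends only on $Z$. Set
$$\theta=1/r^2\quad,\qquad L=Q^\theta\quad,\qquad H=Q^{1/r}L^5\quad.$$
We consider the polynomials $f\in z_1^c+S$ with $|f|\le H$. The ring
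$R_f=\Zbb[z_1,z_2]/(\Psi,f)$ is free on the monomials listed in~(1). Let
$\mathcal F$ consist of those $f$ for which $K=R_f\otimes\Qbb$ is a field
with at least $L/(\log L)^2$ primes of norm in $[L,2L]$. The point $\zeta$
is the class of $(z_1,z_2)$. Then (2) holds, and $|\zeta|\le Q^{O(1)}$.

{\em The discriminant.} The discriminant of $R_f$ is a polynomial in the
coefficients of $f$. To find its degree, restrict it to a general line
$f+sf_1$. The total space over this line is the open set $f_1\ne0$ of
$Z_\Cbb$, mapping with degree $\nu$. So the degree is the ramification of
the normalization over the line, plus at most twice the $\delta$-invariant
of $Z$. By Riemann--Hurwitz it is at most $2\nu+O(1)$. Hence
$d_K\ll H^{2\nu+O(1)}=Q^{2+O(1/c)}$, which proves~(1) for large $c$.

{\em The exceptional pairs.} A nonzero function on $Z$ of bounded degree,
with integer coefficients of size $Q^{O(1)}$, vanishes at no more than
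$Q^{1+o(1)}$ pairs. Indeed, let $a$ be a nonzero coefficient of its
resultant with $\Psi$. The function has $O(1)$ zeros modulo $p\nmid a$ and
$O(p)$ zeros modulo $p\mid a$, and $\sum_{e<2Q}\gcd(e,a)\le Q^{1+o(1)}$.

We apply this twice. First, let $I\subset S$ be the sublattice of
functions vanishing at a given pair. It has index $e$. There are
$O(Q^{1-\theta})$ elements of $S$ of size at most $Q^{1/r-1/r^3}$. So
outside $Q^{2-\theta+o(1)}$ pairs we have $\lambda_1(I)>Q^{1/r-1/r^3}$,
and hence
$$\lambda_r(I)\ll Q^{1/r+\theta}=H/L^4\quad.$$
Second, the total space $\Psi=f=0$ over all $f$ is isomorphic to
$Z\times\Abb^{r-1}$, which is integral. By Hilbert's irreducibility
theorem, in the quantitative form due to Cohen (\cite{Se}, Chapter~13),
$R_f\otimes\Qbb$ is a field for all but $O(H^{r-1/2}\log H)$ of our $f$.
So outside $Q^{2+o(1)}H^{-1/4}$ pairs, at most $H^{r-1/4}/Q$ of the $f$
vanishing at the pair fail to give a field.

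{\em The other pairs.} Fix a pair that is not exceptional. The $f$
vanishing at it form a coset of $I$. Those of size at most $H$ contain a
box in a reduced basis of $I$, with sides $\gg L^4$ and $\gg H^r/Q$
points. For $p\mid e$, the derivative of $f$ along $Z$ at $z\bmod p$ is a
nonconstant affine function of the coordinates in this basis.

Let $q=Q^{o(1)}$ be the product of the $p\mid e$ with
$p\le\log Q/\sqrt{\log\log Q}$. Restrict the box to a class modulo $qI$ on
which the derivative is nonzero for all $p\mid q$. We get a box $\Pi$ with
sides at least $L^3$ and at least $H^rQ^{-1-o(1)}$ points. For each
remaining $p\mid e$, the derivative vanishes on a proportion at most
$1/p+L^{-3}$ of $\Pi$. These proportions add up to $o(1)$, since $e$ has
$O(\log Q/\log\log Q)$ prime factors. So a proportion $1-o(1)$ of the
$f\in\Pi$ give a field and have a simple zero at $z$ modulo every
$p\mid e$. By Hensel's lemma these lift the pair.

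It remains to see that most of them belong to $\mathcal F$. There are
$\gg L/\log L$ primes $l\in[L,2L]$, not dividing $e$, that split
completely in the field of constants of $Z$. For each of them $Z$ has at
least $l/2$ smooth points modulo $l$, by Weil's bound. A random $f$ modulo
$l$ has a simple zero at a given one with probability $(l-1)/l^2$, and it
has at most $\nu$ zeros. So it has such a zero with probability at least
$1/3\nu$, and this zero gives a prime of norm $l$. For two such primes,
$\Pi$ is equidistributed modulo $ll'$ up to a factor $1+O(1/L)$. By
Chebyshev's inequality, a proportion $1-o(1)$ of the $f\in\Pi$ yield
$\gg L/\log L$ primes. As $\#\mathcal F\ll H^r$, this proves~(3).
\end{proof}

\subsection{}\label{normforms}
Fix $\eps\in(0,1/2)$, and let $X_i\le T^{(1+2\eps)u_i}$. For each $i$ let
$K_i$ be a field of degree $\nu_i$ with $d_{K_i}\le T^3$, and let
$(\zeta_i,y_i)$ be a generic integral point of $Z_i\times\Abb^{14}$ over
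$K_i$, of size $T^{O(1)}$. Let $\fb_i$ be an integral ideal with
$$\Nm\fb_i\gg T^{\nu_i}/X_i\quad,\qquad\lambda_{\nu_i}(\fb_i)\le T\quad.$$
Take a reduced basis $(r_{il})$ of $\fb_i$ and an element
$\alpha_i^0\in\fb_i$ of size $\ll T$. Put
$$\alpha_i(j)=\alpha_i^0+\sum_lj_{il}\,r_{il}\quad,\qquad
g_i(j)=g_i(\zeta_i,y_i,\alpha_i(j))\quad.$$
No two conjugates of $\alpha_i(j)$ are proportional, so these data form a
system, with $n=3$. Its primitive norms $P_i=\Nm\alpha_i/\Nm\fb_i$ have
size $\ll X_i$.

\begin{lemma}\label{normsystem}
If the $\nu_i$ are large in terms of $\eps$, this system has three
independent solutions of bounded degree and size at most
$T^{\sigma(u)+O(\eps)}$. For any solution $x$, any integer point $j$ and
any prime $\fp\nmid\fb_i$ of $K_i$,
\begin{equation}\label{congr}
\adj g_i(j)\cdot x(j)\in\alpha_i(j)^{\delta_i}\,O_\fp^3\quad.
\end{equation}
\end{lemma}

\begin{proof}
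Fix $i$ and drop it from the notation. By \S\ref{facts}(3), $K$ has a
basis of elements $\beta\in\fb^{1-\delta}$ of size
$\ll(d_K\Nm\fb^{1-\delta})^{1/\nu}$. The coefficients of
$\beta\alpha^\delta$ lie in $\fb$, so we can write
$\beta\alpha^\delta=\sum Q_lr_l$ with $Q_l\in\Zbb[j]$. By
\S\ref{facts}(1),
$$|Q_l|\ll\frac{|\beta|\,T^\delta}{(\Nm\fb)^{1/\nu}}
\ll(X^\delta d_K)^{1/\nu}\le T^\eps$$
for large $\nu$. The derivation
$\partial=\sum Q_l\,\partial/\partial j_l$ satisfies
$\partial\alpha=\beta\alpha^\delta$, and it kills the data belonging to
the other indices. If $x=gx'$ with $x'\in\cO^3$, then
$\partial x\in g\cO^3+\alpha^\delta\cO^3=g\cO^3$. So $\partial$ preserves
solutions.

As $i$ and $\beta$ vary, these derivations span all derivations of
$\Qbb(j)$. Hence a stable subspace comes from a subspace
$W\subset\Qbb^3$. By \S\ref{taylor}(b) we have $c_i(W)=\delta_i-w_i(W)$,
so
$$\fh/\fh(W)\ll\prod X_i^{w_i(W)}\le T^{(1+2\eps)\sigma(u)\codim W}
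\quad.$$
Proposition~\ref{engine} gives the first claim. For the second,
$\adj g\cdot x$ is divisible by $\alpha^\delta$ in $K[j]$. The content of
$\alpha$ is $\fb$, so the quotient is $\fp$-integral by Gauss's lemma.
\end{proof}

\subsection{}\label{double}
\begin{proof}[Proof of Theorem~\ref{limits}]
Apply Lemma~\ref{smalldisc} to $Z_i$ and $Q_i=T^{u_i}$, with $\nu_i$
large. Let $m_i$ be the least integer with $m_i\theta_i\ge\eps$, and put
$X_i=Q_i^{1+m_i\theta_i}$. For all fields in $\mathcal F_i$,
$$Q_i^{\eps/2}\sqrt{d_{K_i}}\le X_i\le Q_i^{1+2\eps}\quad.$$

Choose at random, uniformly and independently for the different $i$, a
member $(K_i,\zeta_i)$ of $\mathcal F_i$, a vector $y_i\in O_{K_i}^{14}$
with $|y_i|\le T$, and an element $\alpha_i\in O_{K_i}$ with
$|\alpha_i-2T|\le T$. Since $\nu_i$ is large, every ideal of norm at most
$T^{\delta_i+4}$ has $\lambda_{\nu_i}\le T^{1/2}$. So $y_i$ and $\alpha_i$
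are equidistributed modulo such ideals, up to a factor $1+o(1)$.

Consider the tuples of factorizations $(\alpha_i)=\fc_i\fb_i$ into
integral ideals, with $X_i\le\Nm\fc_i\le2^{m_i+1}X_i$. Then
$\Nm\fb_i\asymp T^{\nu_i}/X_i$. Call a tuple {\em bad\/} if there are no
three independent $x\in\Zbb^3$ of size at most $T^{\sigma(u)+C\eps}$ such
that
$$\adj g_i(\zeta_i,y_i,\alpha_i)\cdot x\in\alpha_i^{\delta_i}O_\fp^3
\qquad\text{for all $i$ and all }\fp\nmid\fb_i\quad.$$
Here $C$ is a large constant, independent of $\eps$. Let $\mathcal N$ be
the number of bad tuples. It is always at most $T^{o(1)}$. We estimate its
expected value in two ways, taking $\eta>0$ small enough in terms of all
previous choices.

{\em Upper bound.} For fixed $\zeta_i$, some $y_i$ makes $(\zeta_i,y_i)$
generic. Indeed, take for its entries suitably spaced powers of the first
coordinate of $\zeta_i$. For large $\nu_i$, the monomials occurring in
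$\mathcal V$ then go to distinct elements of the basis in
Lemma~\ref{smalldisc}(1). So the non-generic $y_i$ lie on a hypersurface
of bounded degree, and they have probability $O(T^{-1/2})$.

Next, suppose that $\lambda_{\nu_i}(\fb_i)>T^{1-\eta}$ for some
factorization. Then there is a nonzero $\beta\in\fd^{-1}\fb_i^{-1}$ of
size $\ll T^{\eta-1}$. The product $\alpha_i\beta$ lies in
$\fc_i\fd^{-1}$ and has size $\ll T^\eta$. As
$\lambda_{\nu_i}(\fd^{-1})\ll1$, there are
$\ll T^{\nu_i\eta}\sqrt{d_{K_i}}$ elements of $\fd^{-1}$ of that size.
Each leaves $T^{o(1)}$ possibilities for $\fc_i$, and a given $\fc_i$
divides $\alpha_i$ with probability $\ll1/X_i$. So this event has
probability at most $T^{\nu_i\eta+o(1)}Q_i^{-\eps/2}\ll T^{-\eta}$.

Finally, fix generic points $(\zeta_i,y_i)$ and ideals $\fb_i$ with
$\lambda_{\nu_i}(\fb_i)\le T^{1-\eta}$. Tile $\prod\fb_i$ by cubes of side
$\lfloor T^\eta\rfloor$ in reduced bases. The cubes meeting the range of
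the $\alpha_i$ consist of elements of size $\ll T$. Apply
Lemma~\ref{normsystem} to each of them. The values of the three solutions
on the cube have size at most $T^{\sigma(u)+C\eps}$ and satisfy
\eqref{congr}. They are independent outside a proportion $O(T^{-\eta})$ of
the cube. So these $\fb_i$ occur in a bad tuple with probability
$\ll T^{-\eta}/\prod\Nm\fb_i$. Summing over the $\fb_i$, we conclude that
$$\mathbb E\,\mathcal N\le T^{-\eta+o(1)}\quad.$$

{\em Lower bound.} Call a prescription bad if
$\lambda_3(\Lambda)>T^{\sigma(u)+C\eps}$. Each prescription lies over
pairs $(e_i,z_i)$. The markers over a given pair have mass at most
$e_i^{-2}$. So the prescriptions involving an exceptional pair of
Lemma~\ref{smalldisc} have mass $O(T^{-\eta})$.

Fix pairs $(e_i,z_i)$ that are not exceptional, and let $\mu$ be the mass
of the bad prescriptions over them. With probability at least
$T^{-o(1)}/\prod Q_i$, each $\zeta_i$ lifts $(e_i,z_i)$. In that case
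choose the embeddings, and let $\fe_i$ be the product of the corresponding
primes. It has norm $e_i$. By Lemma~\ref{smalldisc}(2), there are at least
$T^{-o(1)}X_i/Q_i$ products $\fa_i$ of $m_i$ distinct primes with norms in
$[Q_i^{\theta_i},2Q_i^{\theta_i}]$ and prime to $e_i$.

For each choice of the $\fa_i$, consider the event that every $\alpha_i$
lies in $\fe_i\fa_i$ and has valuation one at each prime of $\fe_i$. Its
probability is at least $T^{-o(1)}/\prod X_i$. Given such $\alpha_i$,
\S\ref{taylor}(a) with $t=\alpha_i$ shows that the $y_i$ define a bad
prescription with probability $\gg\mu\prod Q_i^2$. When they do, the tuple
$\fc_i=\fe_i\fa_i$ is bad. Indeed, $\fe_i$ is prime to $\fb_i$, so the
congruences defining a bad tuple force $x\in\Lambda$.

Multiplying these estimates, the pairs $(e_i,z_i)$ contribute at least
$$T^{-o(1)}\,\mu\prod_i\frac1{Q_i}\cdot\frac{X_i}{Q_i}\cdot\frac1{X_i}
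\cdot Q_i^2=T^{-o(1)}\mu\quad.$$
A given $\fc_i$ has $T^{o(1)}$ divisors $\fe_i$, and $\fe_i$ and $\zeta_i$
determine $(e_i,z_i)$. So each bad tuple is counted at most $T^{o(1)}$
times. It follows that the bad prescriptions have mass at most
$$T^{o(1)}\,\mathbb E\,\mathcal N+O(T^{-\eta})\le T^{-\eta+o(1)}\quad.$$
Every other prescription is realized by a reduced basis of $\Lambda$, of
size $\ll T^{\sigma(u)+C\eps}$. Renaming $\eps$ and $\eta$ gives the
theorem.
\end{proof}

Lemma~\ref{smalldisc} is where the argument is tied to plane curves. For
surfaces in $\Pbb^3$ the limits are parametrized by varieties of higher
dimension, and we do not have a corresponding statement. In all our
theorems the exponent $\eta$ is very small, and we make no claim about its
best value.


\section{Examples}\label{exs}

\subsection{}\label{syz}
Let $f_0,\dots,f_N$ be integral forms of degree $k$ on $\Pbb^N$ with no
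common zero, and let $E$ be the kernel of
$(f_0,\dots,f_N):\cO^{N+1}\to\cO(k)$. This bundle is the pull-back of
$\Omega^1(1)$ by a finite map, so it is semistable, of slope $-k/N$. By
Theorem~\ref{main}, for almost all $y$ the equation
$$f_0(y)x_0+\dots+f_N(y)x_N=0$$
has $N$ independent solutions of size at most $T^{k/N+\eps}$, and no
nonzero solution of size less than $T^{k/N-\eps}$. This includes the case
considered in \S\ref{powers}.

For $N=3$, intersect this plane with a fixed general surface of degree
$d\ge3$. Outside a set of codimension two the section is smooth or has a
single node, so it is semistable. Eliminating one variable gives an
equation of size about $T^{dk}$. By Corollary~\ref{equations}, the
smallest translate has size $T^{dk/3+O(\eps)}$ for almost all primitive
$y$.

\subsection{}
For the same bundle, $X=\Pbb(E^{\oplus\ell})$ is the complete intersection
$$\sum_{i=0}^Nf_i(y)\,\gamma_{ic}=0\qquad(c=1,\dots,\ell)$$
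in $\Pbb^N\times\Pbb^{\ell(N+1)-1}$. Here $\kappa=N+1$. For
$\ell\ge N\ge2$, Theorem~\ref{manin} gives
$$\#\{P\in X^\circ(\Qbb):\mathcal H(P)\le T\}\sim
\frac{\tau(X)}{\ell N(N+1)}\,T\log T\quad,$$
with no restriction on $k$ in terms of $N$.

The identity component of the automorphism group of $X$ acts on $\Pbb^N$
and preserves the isomorphism class of $E$. So it preserves the ideal
$(f_0,\dots,f_N)$, which is the annihilator of $\bigoplus_aH^1(E(a))$.
For general forms of degree $k\ge3$ the action on $\Pbb^N$ is therefore
trivial, and $X$ has no dense orbit.

\subsection{}
Finally, consider the septic
$$x^3z^4-2x^2y^3z^2+xy^6-4xy^5z-y^7=0$$
studied in \cite{AF}, \S2.2 and \S5. Let $Y_1$ be its divisor of type~V,
marked by the germ
$$\begin{pmatrix}1&0&0\\t^8&t^9&0\\t^{12}&\frac32t^{13}&t^{14}
\end{pmatrix}\quad.$$
The limit is a pair of quadritangent conics together with a triple line.
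Here $\delta_1=23$. Among lines of $\Pbb^2$, $w_1$ is largest for $z=0$,
where it equals $12$. Among points it is largest for $(1:0:0)$, where it
equals $21$.

Let $Y_2$ be the divisor of type~II, whose limit is a conic together with
a multiple tangent line. It is marked by one-parameter subgroups with
weights $(0,1,2)$ at general points of the curve. So $\delta_2=3$, and
$w_2$ equals $0$ on lines and $1$ on points. Hence
$$\sigma(u)=\max\left\{12u_1\,,\ \frac{21u_1+u_2}2\,,\
\frac{23u_1}3+u_2\right\}\quad.$$

Suppose we ask for the first limit modulo a prime $p\asymp T$ and the
second modulo a prime of size $p^{v}$. By Theorem~\ref{limits}, for all
but a proportion $O(T^{-\eta})$ of such requests the smallest matrix has
size $p^{\sigma+O(\eps)}$, where
$$\sigma=\begin{cases}
12&\text{if }0<v\le3,\\
(21+v)/2&\text{if }3\le v\le17/3,\\
23/3+v&\text{if }v\ge17/3.
\end{cases}$$
In the first range the size is dictated by the tangent line at the
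singular point, and in the second by the singular point itself. In the
third it is dictated by the determinant alone.


\end{document}
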